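\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
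\newcommand{\cV}{\mathcal{V}}
\newcommand{\My}{\mathsf{M}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Minimal projective varieties close to Miyaoka's equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform stability theorem for Miyaoka's inequality $3c_2\ge c_1^2$ in every dimension and every Kodaira dimension. Consider a polarized minimal terminal variety whose canonical class is bounded at the scale of the Seshadri constant. If its average Miyaoka defect is small at that scale, then it is fibred by Kummer varieties, by curves of bounded genus, or by smooth ball quotient surfaces of bounded volume. The threshold is independent of the variety and of the polarization. We also prove an analogue of the fibration theorems of collapsing theory for non-uniruled projective manifolds, with Chern numbers in place of curvature bounds.
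\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Miyaoka \cite{Miy87} showed that a minimal projective terminal variety $X$ of dimension $n$ satisfies
\begin{equation}\label{eq-miy}
\big(3c_2(X)-c_1(X)^2\big)D_1\cdots D_{n-2}\ge0
\end{equation}
for all nef divisors $D_i$. We study the following question.

\begin{prob}[Stability of Miyaoka's equality]
What is the structure of $X$ when the left-hand side of \eqref{eq-miy} is small but not zero?
\end{prob}

Exact equality is well understood. After the work of \cite{Yau77, Miy84, PW96, GKP16b, LT18, IM22}, Iwai, Matsumura and M\"uller \cite{IMM} classified the minimal klt varieties attaining it for ample $D_i$. Up to quasi-\'etale covers, they are abelian varieties, abelian schemes over curves, and products of an abelian variety with a ball quotient surface. See \cite{Mul26, IJZ26} for further developments, and \cite{Wil97, OS01} for nef classes orthogonal to $c_2$ on Calabi--Yau threefolds. The classification rests on the flat bundles that equality produces, and these disappear as soon as the defect is positive. Integrality does not help, since the polarization may have arbitrary denominators. Nor is there a compactness argument, since minimal varieties are unbounded.

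Our main result shows that the three building blocks of \cite{IMM} survive. We write $\ep(H)$ for the Seshadri constant of $H$ at a very general point. A \emph{Kummer variety} is a variety of positive dimension that receives a dominant, generically finite rational map from an abelian variety. A \emph{fibration} is a dominant rational map with irreducible general fibre; its base may be a point.

\begin{thm}[Main result]\label{thm-main}
For $n\ge2$ and $\Lambda>0$ there are $\eta,C>0$ with the following property. Let $X$ be a projective terminal variety of dimension $n$ with $K_X$ nef, let $H$ be an ample $\Q$-divisor, and put $\ep=\ep(H)$. Assume that $\Lambda H-\ep K_X$ is nef and that
\[
\ep^2\,\big(3c_2(X)-c_1(X)^2\big)H^{n-2}\le\eta\,H^n.
\]
Then $X$ has a fibration whose general fibre $W$ is one of the following$:$
\begin{itemize}
\item[$(i)$] a Kummer variety$;$
\item[$(ii)$] a curve of geometric genus between $2$ and $C$, with $H\cdot W\le C\ep$$;$
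\item[$(iii)$] a smooth surface uniformized by the unit ball in $\C^2$, with $K_W^2\le C$ and $H^2\cdot W\le C\ep^2$. In this case the fibration is almost holomorphic.
\end{itemize}
\end{thm}

The hypotheses are invariant under rescaling $H$. The first is the cohomological form of a lower bound on the Ricci curvature. Each case occurs. Indeed, let $W$ be an abelian variety, a curve of genus at least two, or a ball quotient surface, and let $Y$ be any minimal manifold. Then $W\times Y$ satisfies the hypotheses for $H=H_W+tH_Y$ with $t\gg0$ and $\Lambda$ independent of $t$. So nothing can be said about the base. If we normalize by the volume, only the first case remains.

\begin{cor}\label{cor-vol}
For $n\ge3$ and $\Lambda>0$ there is $\eta>0$ with the following property. Let $X$ be a minimal projective terminal $n$-fold that is not fibred by Kummer varieties. Let $H$ be an ample $\Q$-divisor such that $\Lambda H-(H^n)^{1/n}K_X$ is nef. Then
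\[
\big(3c_2(X)-c_1(X)^2\big)H^{n-2}\ge\eta\,(H^n)^{1-2/n}.
\]
\end{cor}

The bound on $K_X$ cannot be dropped here. To see this, take the product of a K3 surface of Picard number one with a curve of genus two, and shrink the curve.

Case $(i)$ comes from a second theorem, which does not require minimality.

\begin{thm}\label{thm-flat}
For $n\ge2$ there is $\eta>0$ with the following property. Let $X$ be a non-uniruled smooth projective $n$-fold, let $H$ be a nef and big $\Q$-divisor, and put $\ep=\ep(H)$. If
\[
\ep\,K_XH^{n-1}\le\eta\,H^n\quad\text{and}\quad
\ep^2\,\big(2c_2(X)-c_1(X)^2\big)H^{n-2}\le\eta\,H^n,
\]
then $X$ is fibred by Kummer varieties.
\end{thm}

This is an algebraic counterpart of the theorems of Gromov and Fukaya \cite{Gro78, Fuk87} on almost flat and collapsed manifolds. Those assume pointwise curvature bounds. Our hypothesis corresponds to an $L^2$ bound, as considered by Cheeger and Tian \cite{CT06} in real dimension four.

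We use the recent theorem that good minimal models exist, from the preprint \cite{OAI}. It is stated as Theorem~\ref{thm-gmm} and enters only in Proposition~\ref{prop-kummer}, in dimension at most $n$. For $n\le3$ the classical results suffice.

\subsection{Overview and outline of proofs}

Section~\ref{sec-sesh} studies the fibration generated by the curves that compute the Seshadri constant up to a bounded factor. Such fibrations go back to \cite{EKL95, HK03, Nak05}; see also \cite{AI20}. The new points are a lower bound for the degree of the conormal sheaf, and the resulting fact that a small canonical class stays small on the fibres.

Section~\ref{sec-main} proves Theorem~\ref{thm-main}. If $K_X$ has small volume on the fibre, we apply Theorem~\ref{thm-flat} to $H+tK_X$. Otherwise we make the Harder--Narasimhan analysis of \cite{Miy87, Lan02, IMM} quantitative and find that the fibre has dimension at most two. When it is a surface, we blow up many fibres and carry Miyaoka's inequality over to the blow-up with a small error. This shows that the defect of the fibre, which is an integer, vanishes.

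Section~\ref{sec-flat} proves Theorem~\ref{thm-flat}. A variant of Bogomolov's restriction argument gives rational functions of small height on the bundle of second-order frames. They define a polarization for which the fibres of this bundle are long. We then find a Seshadri fibre with a parallelism whose poles have small degree. Here we compare jets at a general point of a product with jets along its diagonal. That idea is taken from the proof of non-vanishing in \cite{OAI} and its versions in characteristic zero \cite{LA26, JE26}; we adapt it to an additive group action and to jets that are only partly generated. The parallelism finally yields a local system of vector fields, and hence an abelian factor.

\section{Preliminary results}

\subsection{Notation and conventions}

Both theorems are proved by contradiction, so all objects depend on a suppressed index $j\to\infty$, and we pass to subsequences freely. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $j$. We write $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. Letters $C,c$ denote positive constants independent of $j$. The auxiliary integers $k,m$ are sufficiently large and divisible, depending on $j$. Real scalars are replaced by nearby rational numbers when necessary.

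A divisor \emph{over} $Y$ is a $\Q$-divisor on a higher smooth model. We omit pull-backs. For divisors, $A\lesssim B$ means that $CB-A$ is pseudo-effective on a common model. Intersection numbers of nef divisors are monotone for this relation, and the relation restricts to very general fibres. If $L$ is nef, a subvariety $V$ through a very general point satisfies $L^{\dim V}V\ge\ep(L)^{\dim V}$.

The \emph{conormal sheaf} $\cN\subset\Omega_Y^1$ of a dominant rational map is the saturated subsheaf generated by forms from the base. Its annihilator is a foliation $\cF$, and $K_\cF=K_Y-\det\cN$.

In order to compose fibrations, we understand the general fibre as the generic fibre. Thus our varieties are geometrically irreducible over a finitely generated extension of $\C$, and their fibrations are defined over that field. Points and numerical notions refer to its algebraic closure, identified with $\C$.

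\subsection{Inequalities}

We use the following standard facts.

\step{{\rm(A)} Siu's inequality \cite[Theorem 2.2.15]{Laz04}.}
On a $d$-fold, let $A,B$ be nef and let $N$ be a product of $g<d$ nef classes. Suppose that $NB^{d-g}>0$ and $NAB^{d-g-1}\le t\,NB^{d-g}$. If $g=0$, then $A\lesssim tB$. In general,
\[
N\,A\,N'\,W\lesssim t\,N\,B\,N'\,W
\]
for the general fibre $W$ of a fibration and any product $N'$ of nef classes of complementary degree. To see this, perturb the factors of $N$ to ample classes and apply the case $g=0$ on a general complete intersection.

\step{{\rm(B)} Bogomolov's inequality \cite{Miy87, Lan15}.}
Let $\sigma$ be a product of $n-2$ nef classes on a smooth $n$-fold, and let $\alpha$ be nef with $\alpha^2\sigma>0$. Let $\cV$ be a torsion-free sheaf, possibly $\Q$-twisted or with a Higgs field. If its Harder--Narasimhan factors for $\alpha\sigma$ have ranks $r_i$ and first Chern classes $x_i$, then
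\[
2\ch_2(\cV)\sigma\le\sum x_i^2\sigma/r_i .
\]
By the Hodge index theorem, $\|x\|^2=2(x\alpha\sigma)^2/\alpha^2\sigma-x^2\sigma$ defines a seminorm.

\step{{\rm(C)} Cotangent slopes.}
Let $Y$ be smooth, $N$ nef, and $K_Y+N$ pseudo-effective. For every movable curve class $\gamma$,
\[
\mu_\gamma^{\max}\big((\Omega^1_Y)^{\otimes i}\big)\le i\,(K_Y+N)\gamma .
\]
Indeed, we may perturb $N$ to an ample class and represent it by a small multiple of a smooth divisor. The orbifold cotangent bundle contains the pull-back of $\Omega^1_Y$, and its quotients have non-negative degree by \cite[Theorem 1.3]{CP19}. Maximal slopes add under tensor products by \cite{GKP16a}.

\step{{\rm(D)} Counting sections.}
Let $H$ be ample on a $d$-fold, and normalize slopes so that $H$ has slope $1$. Suppose that a torsion-free sheaf $\cV$ has maximal slope at most $\mu$ on a general complete intersection curve of a very ample system $|NH|$. Successive restriction to hyperplanes gives
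\[
h^0(\cV)\le\rk\cV\cdot H^d\,(\mu+a)_+^d/d!,
\]
with $a$ independent of $\cV$. By the Mehta--Ramanathan theorem, a single $N$ preserves the slopes of all Schur powers of a given bundle. The term $a$ is negligible once $k$ and $m$ are large.

\subsection{Direct images and good minimal models}

We need the following form of weak positivity.

\begin{thm}[{\cite[Theorem 4.13]{Cam04}, \cite{BP08}}]\label{thm-wp}
Let $f\colon Y\to B$ be a surjective morphism of smooth projective varieties with connected general fibre $W$. Let $\Delta$ be an effective $\Q$-divisor such that $(W,\Delta|_W)$ is klt and $K_W+\Delta|_W$ is big. Then $K_{Y/B}+\Delta$ is pseudo-effective, and $f_*\cO(m(K_{Y/B}+\Delta))$ is weakly positive.
\end{thm}

Together with finite generation \cite{BCHM}, this has the following consequence. For $A$ ample on $B$, the sections of $m(K_{Y/B}+\Delta+A)+E$ restrict onto $H^0(W,m(K_W+\Delta|_W))$, where $E$ is an effective divisor lying over a subset of codimension at least two.

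\begin{thm}[{\cite[Sections 1--2]{OAI}}]\label{thm-gmm}
A projective klt pair with rational boundary and pseudo-effective log canonical divisor has a good minimal model.
\end{thm}

\section{Seshadri fibrations}\label{sec-sesh}

\subsection{Construction and conormal sheaf}

\begin{prop}\label{prop-leaf}
Let $L$ be nef and big on a smooth projective variety $Z$, and let $0<R\lesssim\ep(L)$. There are $\tau\gg R$ and a fibration $Z\dashrightarrow B$, with $\dim B=b$ and general fibre $W$ of dimension $e$, satisfying the following properties$:$
\begin{itemize}
\item[$(1)$] A curve $\Gamma$ through a very general point $x$ that is not contained in the fibre through $x$ has $L\Gamma\ge\tau\mult_x\Gamma$. In particular, $e>0$ if $\ep(L)\lesssim R$.
\item[$(2)$] $L^eW\lesssim R^e$.
\item[$(3)$] If $R\ll m/k\le\tau/8$, the $m$-jets of sections of $kL$ at a general point span a space of dimension $\gtrsim(Rk)^em^b$.
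\item[$(4)$] Let $Y\to Z$ be surjective with $Y$ smooth. Let $\gamma$ be a movable class on $Y$ with $L\gamma\lesssim1$ and $\mu^{\max}_\gamma(\Omega^1_Y)\lesssim\lambda$, where $\lambda>0$. Then the conormal sheaf of $Y\dashrightarrow B$ has degree at least $-C(\lambda+1/\tau)$.
\end{itemize}
The fibration is preserved by every connected group of automorphisms of $Z$.
\end{prop}

We call it the \emph{Seshadri fibration at scale $R$}.

\begin{proof}
Call a pointed curve $(\Gamma,x)$ \emph{$t$-short} if $x$ is very general and $L\Gamma<tR\mult_x\Gamma$. Such curves form countably many covering families. Start with $V_0=\{x\}$. If the curves of one family that are pointed at general points of $V_i$ are not all contained in $V_i$, they sweep out an irreducible variety $V_{i+1}\supsetneq V_i$. The process ends with the smallest subvariety $W(x)\ni x$ that contains the $t$-short curves pointed on it. For general $y\in W(x)$ we have $W(y)\subset W(x)$, and equality follows by dimension. So the $W(x)$ are the fibres of a canonical fibration.

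Their dimension is bounded and non-decreasing in $t$. By a diagonal argument, it takes the same value at a constant $t_0$ and at some $t_1\gg1$. We take this fibration and $\tau=t_1R$, which gives (1).

A section of $kL$ with multiplicity at least $t_0Rk$ at $x$ vanishes on each $t_0$-short curve $(\Gamma,x)$. The differentiation lemma \cite[Proposition 2.3]{EKL95}, \cite{Nak05} then gives $\mult_\Gamma s\ge\mult_xs-t_0Rk$ for every section $s$. Iterating along the $V_i$, we obtain
\begin{equation}\label{eq-ekl}
\mult_Ws\ge\mult_xs-et_0Rk .
\end{equation}
The same argument on $W$ shows that non-zero sections of $kL|_W$ have multiplicity at most $et_0Rk$ at a very general point. This proves (2).

For (3) we may assume $b>0$. We may also assume that $L$ is ample, since the sections of a small ample perturbation of $L/2$ embed into those of $L$. Blow up $x$, with exceptional divisor $E$, and choose $r\asymp R$ with $L-2rE$ ample. Let $Z'$ be the intersection of general members $D_1,\dots,D_e$ of a very ample system $|k_1(L-rE)|$. It meets the strict transform of $W$ in a finite set. So $L-\frac\tau2E$ is ample on $Z'$ by (1).

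For $a\in\mathbb{N}^e$ with $|a|k_1\le k/2$, put $k_a=k-|a|k_1$. By Fujita's vanishing theorem, the sections of $k_a(L-rE)$ surject onto the sections over the scheme $Z'\cap(m-rk)E$. These form a space of dimension $\gtrsim(rk_1)^em^b$. Multiply lifts of a basis by $\prod D_i^{a_i}$. As $a$ varies, the resulting sections of $kL$ have independent $m$-jets at $x$, because the $D_i$ form a regular sequence on $(m-rk)E$. This proves (3).

For (4), let $\cN$ be the conormal sheaf, and let $\cN/\cN_1$ be its last Harder--Narasimhan factor, of slope $-s$. We may assume $s>0$. Let $\cN'\supset\cN$ be the conormal sheaf of $Y\to Z$. Then $\cN'/\cN$ has rank $e$ and maximal slope $\lesssim\lambda+s$.

Put $m=\tau k/8$. The sections of $kL$ on $Z$ generate a subsheaf $\mathcal{I}$ of the bundle of $m$-jets on $Y$, and $\deg\mathcal{I}\ge0$. Filter it by order, and then by $\cN_1\subset\cN\subset\cN'$. In codimension one, its graded pieces embed into the sheaves
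\[
S^{a_1}\cN_1\otimes S^{a_2}(\cN/\cN_1)\otimes S^{a_3}(\cN'/\cN)\otimes\cO(kL),\qquad a_1+a_2+a_3\le m,
\]
and $a_3\lesssim Rk$ by \eqref{eq-ekl}. The pieces with $a_2\le cm$ have total rank at most $Cc(Rk)^em^b$. By (3), the average of $a_2$ is therefore $\gtrsim m$. Summing degrees gives
\[
sm\lesssim\lambda m+sRk+k .
\]
Since $Rk\ll m$, we get $s\lesssim\lambda+1/\tau$.
\end{proof}

\subsection{Canonical classes of the fibres}

\begin{defn}\label{def-model}
A \emph{model of level $\lambda>0$} is a triple $(Y,L,\gamma)$, where $Y$ is smooth and projective, $L$ is nef and big, and $\gamma$ is a movable curve class, such that:
\begin{itemize}
\item[(a)] $K_Y+C\lambda L$ is pseudo-effective;
\item[(b)] $K_Y\gamma\lesssim\lambda$ and $L\gamma\lesssim1$;
\item[(c)] every nef divisor $M$ over $Y$ satisfies $M\lesssim(M\gamma)L$.
\end{itemize}
Degrees on a model are taken with respect to $\gamma$.
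\end{defn}

By (C), a model has $|K_Y\gamma|\lesssim\lambda$ and $\mu^{\max}(\Omega^1_Y)\lesssim\lambda$. We may increase $\lambda$. We may also replace $Y$ by a higher smooth model, pulling back $L$ and $\gamma$; the new exceptional divisors have degree zero.

\begin{prop}\label{prop-her}
Let $(Y,L,\gamma)$ be a model of level $\lambda$. Let $Y\to B$ be a fibration that is a morphism, with conormal sheaf of degree at least $-C\lambda$ and general fibre $W$ of dimension $e>0$. Let $D$ be a reduced snc divisor of degree $\lesssim\lambda$. Then there is a model $(W,L|_W,\gamma_W)$ of level $\lambda$ on which $D|_W$ has degree $\lesssim\lambda$. Moreover, $\vol(K_W+\lambda L|_W)\lesssim\lambda^eL^eW$ and
\begin{equation}\label{eq-count}
h^0\big(W,S^i\Omega^1_W\otimes\cO(kL)\big)\lesssim(i+1)^{e-1}(k+\lambda i)^e\,L^eW\qquad(i\ge0).
\end{equation}
\end{prop}

\begin{proof}
With $C$ as in (a), choose a klt boundary $\Delta\sim_\Q\frac12D+2C\lambda L$. By \cite{BCHM}, on a resolution of the map from $W$ to the canonical model we can write
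\[
K_W+\Delta|_W=\lambda L'+N .
\]
Here $L'$ is semi-ample and big, $N$ is effective, and $L'^{e-1}$ has degree zero on $N$ and on all divisors exceptional over $W$. The nef divisor $C\lambda L|_W$ lies below $K_W+\Delta|_W$, hence below its positive part. Thus $L|_W\lesssim L'$.

We claim that $L'\lesssim L|_W$. Modify $Y\to B$, without changing the generic fibre, to an equidimensional morphism with normal total space, smooth base and snc discriminant. Take a Galois Kawamata cover $B'\to B$ such that the normalized base change $Y'\to B'$ has reduced fibres in codimension one. Then $K_{Y'/B'}$ is the pull-back of $K_\cF$, where $\cF$ is the foliation by the fibres.

Let $A$ be ample on $B$ and let $t>0$. Apply Theorem~\ref{thm-wp} on a resolution of $Y'$. By equidimensionality, it gives a subsystem of $|m(K_{Y'/B'}+\Delta+tA)|$ that is complete on the general fibre. Average the Galois conjugates of its moving part and divide by $m$. We obtain a nef divisor $M$ over $Y$ such that $M|_W=\lambda L'$, and whose trace on $Y$ lies below that of $K_\cF+\Delta+tA$. We have $K_\cF\gamma\lesssim\lambda$ by assumption, so $M\gamma\lesssim\lambda$ for small $t$. Now (c) gives $M\lesssim\lambda L$, and the claim follows.

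Put $\gamma_W=L'^{e-1}/L'^e$. Then $(K_W+\Delta)\gamma_W=\lambda$. Property (a) restricts to $W$, so (b) and the bound on $D|_W$ follow. Property (c) follows from (A) and the claim. The claim also gives the volume bound. Finally, \eqref{eq-count} follows from (C) and (D) for a small ample perturbation of $L'$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

In this section we assume Theorem~\ref{thm-flat}. Write $K=K_X$ and $\My=3c_2(X)-K^2$. If Theorem~\ref{thm-main} fails, we are in the following situation.

\begin{setup}\label{setup}
We have a sequence $(X,H)$ with $\ep(H)=1$, with $\Lambda H-K$ nef, and with $\My H^{n-2}\ll H^n$. The $j$-th term violates the conclusion with $C=j$. Let $W$ be the general fibre of the Seshadri fibration at scale $1$ on a resolution of $X$. Then $e=\dim W>0$ and $H^eW\asymp1$.
\end{setup}

\subsection{Case of $K^eW\ll1$}\label{ssec-small}

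Put $H_t=H+tK$, and let $t\to\infty$ sufficiently slowly. Since $H_t^eW\ll t^e$, we have $\ep(H_t)\ll t$. Clearly $KH_t^{n-1}\le H_t^n/t$. Moreover $2c_2-K^2=\frac23\My-\frac13K^2$, so \eqref{eq-miy} gives
\[
(2c_2-K^2)H_t^{n-2}\le(1+\Lambda t)^{n-2}\,\My H^{n-2}\le H_t^n/t^2 .
\]
By Theorem~\ref{thm-flat}, applied on a resolution, $X$ is fibred by Kummer varieties. This is a contradiction.

\begin{proof}[Proof of Corollary \ref{cor-vol}]
Consider a sequence of counterexamples with $H^n=1$ and $\My H^{n-2}\ll1$. Since $n\ge3$, the Miyaoka--Yau inequality \cite{GKPT19} and \eqref{eq-miy} give $K^n\lesssim\My K^{n-2}\lesssim\My H^{n-2}\ll1$. The preceding argument applies with $W=X$.
\end{proof}

\subsection{Case of $K^eW\gtrsim1$}

Since $X$ is terminal, $K_W-K|_W$ is effective, so $W$ is of general type. A resolution of $X$, with $H$ and $H^{n-1}/H^n$, is a model of level $1$. Propositions~\ref{prop-leaf}(4) and~\ref{prop-her} give
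\begin{equation}\label{eq-bdd}
\vol(K_W+H|_W)\lesssim1 .
\end{equation}
If $e=1$, conclusion $(ii)$ holds. So assume $e\ge2$. Repeated use of (A) shows that
\begin{equation}\label{eq-ki}
K^iH^{n-i}\asymp H^n\qquad(0\le i\le e).
\end{equation}

\begin{lem}\label{lem-rank2}
Let $\alpha=K+tH$ with $t>0$ constant. The maximal destabilizing subsheaf $\cE\subset\Omega_X^{[1]}$ for $K\alpha^{n-2}$ has rank two. The class $P=K-c_1(\cE)$ satisfies $|PK\alpha^{n-2}|\ll H^n$ and $|P\alpha^{n-1}|\ll H^n$.
\end{lem}

\begin{proof}
We follow \cite[Section 4.2]{IMM} and keep the error terms. All products are taken against $\alpha^{n-2}$. We have $K^2\asymp\alpha^2\asymp H^n$ and $\My\ll H^n$. Let $x_i,r_i$ be as in (B) for $\Omega_X^{[1]}$, and write $x_1=r_1sK+y$ with $yK=0$. Generic semipositivity and the Hodge index theorem give
\[
0<s\le1/r_1,\qquad y^2\le0,\qquad\sum_{i\ge2}x_i^2/r_i\le s(1-r_1s)K^2 .
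\]
The Higgs sheaf $\cE\oplus\cO_X$ is stable \cite[Section 2.4]{IMM}. Applying Bogomolov's inequality to it and to the other factors, we obtain
\[
2c_2\ge\Big(1-s+\frac{r_1}{r_1+1}s^2\Big)K^2-\frac{y^2}{r_1+1}.
\]
If $r_1\ge3$, this gives $2c_2\ge\frac34K^2$. If $r_1=1$, the Higgs inequality says $x_1^2\le0$, and then $2c_2\ge(1-s+s^2)K^2\ge\frac34K^2$. Both contradict $\My\ll K^2$. Hence $r_1=2$ and
\[
2\My\ge(1-s)(1-2s)K^2-y^2 .
\]
Since $P=(1-2s)K-y$, the estimates follow from the Hodge index theorem.
\end{proof}

\begin{lem}
We have $e=2$.
\end{lem}

\begin{proof}
Suppose that $e\ge3$. We may assume that the ratios $K^iH^{n-i}/H^n$ converge. Let $\nu$ be the last index with non-zero limit; then $\nu\ge3$ by \eqref{eq-ki}. The limit of $nK\alpha^{n-1}/\alpha^n$ tends to $\nu$ as $t\to0$. So for a small constant $t$, Lemma~\ref{lem-rank2} gives $c_1(\cE)\alpha^{n-1}>\frac2n\alpha^n$.

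Let $\Delta\sim_\Q tH$ be a small multiple of a general hypersurface. The orbifold cotangent sheaf of $(X,\Delta)$ contains the pull-back of $\cE$, and it is semistable for $K+\Delta=\alpha$ by \cite{GT22}. Its slope is $\alpha^n/n$, a contradiction.
\end{proof}

By \eqref{eq-bdd} and \cite{Yau77, Miy84}, the next proposition gives conclusion $(iii)$ and completes the proof of Theorem~\ref{thm-main}.

\begin{prop}
The Seshadri fibration is almost holomorphic on $X$. Its general fibre is a smooth minimal surface with $3c_2=c_1^2$.
\end{prop}

\begin{proof}
If $n=2$, then $\My$ is an integer tending to zero. So let $b=n-2>0$. Flatten the fibration over a smooth base and resolve. We get $f\colon\widetilde X\to B$ such that every divisor lying over a subset of codimension at least two in $B$ is exceptional over $X$. The class
\[
A=f_*(H^3)/(4H^2W)
\]
is nef, as one sees on the flat model.

\step{Step 1: The base is large.}
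The sequence $H^{2+i}A^{b-i}$ is log-concave and its first ratio is $4$. Hence $A^b\gtrsim H^n$.

Let $\Gamma\subset B$ be a curve with multiplicity $\mu$ at a very general point, and let $x$ be a very general point above it. Cut the threefold over $\Gamma$ with two general $\Q$-divisors of class $H$ having multiplicity $\frac12$ at $x$. This gives a $1$-cycle of $H$-degree $\lesssim A\Gamma$ and multiplicity at least $\mu/4$ at $x$, with no component in the fibre through $x$. By Proposition~\ref{prop-leaf}(1), we get $\ep(A)\gg1$.

It follows that $K_B+\theta A$ is pseudo-effective for $\theta=3b/\ep(A)\ll1$. Otherwise \cite{BDPP, MM86} would cover $B$ with curves of $A$-degree at most $2b/\theta$.

\step{Step 2: A uniform form of weak positivity.}
By \eqref{eq-bdd}, the minimal models $W_0$ of the surfaces $W$ form a bounded family, and the push-forward of $H|_W$ is a nef class of bounded degree. So there is a constant $c>0$ such that the push-forward to $W_0$ of every effective $\Q$-divisor $\Theta\equiv cH|_W$ is klt.

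The conclusions of Theorem~\ref{thm-wp} then hold whenever $\Delta\ge0$ and $\Delta|_W\equiv cH|_W$. Indeed, on a log resolution, replace $\Delta|_W$ by its minimum with the positive part of the crepant pull-back of the klt pair on $W_0$. The new boundary is klt and has the same log pluricanonical forms on $W$.

\step{Step 3: We have $A\lesssim H$.}
Let $\Gamma\subset X$ be a very general complete intersection curve of class proportional to $H^{n-1}$. It lifts to $\widetilde X$, avoids the exceptional divisors, and maps into the locus over which $f$ is flat. On the Gorenstein threefold $\widetilde X\times_B\Gamma$ we have $H^3>3H^2A$. So $H-A$ is big there by Siu's inequality.

Apply Step 2 on a resolution of this threefold, with $\Delta\sim_\Q c(H-A)$. The direct image on $\Gamma$ is nef. Evaluating along the tautological section, which meets a very general fibre in a very general point, gives
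\[
(K_{\widetilde X/B}+cH-cA)\Gamma\ge0 .
\]
By Step 1, $(c-\theta)A\Gamma\le(K+cH)\Gamma\lesssim H\Gamma$. Now (A) gives $A\lesssim H$. Perturbing $A$, we may assume that it is ample.

\step{Step 4: The fibres are disjoint.}
Put $\alpha=K+cH$, and choose a constant $c'>0$ with $cH-3c'A$ big. There is an effective $\Delta\sim_\Q cH+K_B-2c'A$. By Step 2, sections of $m(K_{\widetilde X}+cH-c'A)$, with poles along vertical divisors exceptional over $X$, restrict onto $H^0(W,m(K_W+cH))$. The product of such a section $s$ with a section $a$ of $mc'A$ is a section of $m\alpha$ on $X$.

Let $p$ be any point in the image of $W$ in $X$. Since $\alpha$ is ample, we can choose $s$ so that $sa$ is non-zero at $p$ whenever $a$ does not vanish on $W$. We can let $a$ vanish on any other given fibre. Thus the fibres over an open subset of $B$ have disjoint images in $X$, and the fibration is almost holomorphic.

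From now on $W$ denotes the fibre in $X$. It misses $\operatorname{Sing}X$, which has codimension at least three. It is smooth and minimal with trivial normal bundle, so $\My W=3c_2(W)-c_1(W)^2$.

\step{Step 5: Blowing up many fibres.}
Take $b$ general members of $|kc'A|$. They meet in $k^b(c'A)^b$ points. Blow up the fibres over these points, and let $E$ be the total exceptional divisor. By Step 4, the stable base locus of $\alpha-E/k$ is disjoint from $E$. As $\alpha$ is nef, so is $\alpha-E/k$. Put $L=\alpha-E/2k$. Since the normal bundles are trivial,
\begin{equation}\label{eq-blow}
\My L^b=\My\alpha^b-(c'/2)^bA^b\cdot\My W .
\end{equation}
We will show that $\My L^b\ge-o(H^n)$. Then Step 1 and \eqref{eq-blow} force the non-negative integer $\My W$ to vanish.

\step{Step 6: Miyaoka's inequality on the blow-up.}
In this step, all intersection numbers are divided by $H^n$. Take $\cE$ and $P$ from Lemma~\ref{lem-rank2}. Pass to a resolution on which $\cE$ defines a subbundle of the pulled-back cotangent sheaf, with quotient $\cG$. The locus over $\operatorname{Sing}X$ does not affect the numbers below. The formal sum of twisted Higgs bundles
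\[
\cV=(\cE\oplus\cO)\langle-K/3\rangle\oplus\cG
\]
has $c_1(\cV)=0$ and $3\ch_2(\cV)=PK-\My$. Its slopes for $K\alpha^b$ are $o(1)$, by Lemma~\ref{lem-rank2}, the stability of $\cE\oplus\cO$, and generic semipositivity.

We show by induction on $i\le b$ that its slopes for $KL^i\alpha^{b-i}$ are $o(1)$. Let $i<b$ and put $\sigma=KL^i\alpha^{b-1-i}$. Since $i<b$,
\[
3\ch_2(\cV)\sigma=(PK-\My)K\alpha^{b-1}\ge-o(1),
\]
by generic semipositivity and \eqref{eq-miy}. For $0\le s\le1$, let $\mu(s)\ge0$ be the maximal slope of $\cV$ for $((1-s)\alpha+sL)\sigma$. The numbers $\alpha^2\sigma$, $\alpha L\sigma$ and $L^2\sigma$ are $\asymp1$. By (B), the maximal destabilizing subsheaf satisfies $\|x_1\|\lesssim\mu(s)+o(1)$. The function $\mu$ is convex, with subgradient $x_1(L-\alpha)\sigma/r_1$. Hence $|\mu'|\lesssim\mu+o(1)$, and Gronwall's lemma completes the induction.

For $i=b$ we obtain $PKL^b=o(1)$, since $\cG$ is a summand of $\cV$. Moreover $K^2L^b\gtrsim1$, so (B) gives $\ch_2(\cV)L^b\le o(1)$. Thus $\My L^b\ge-o(1)$.
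\end{proof}

\section{Proof of Theorem \ref{thm-flat}}\label{sec-flat}

Consider a sequence of counterexamples. After perturbing and rescaling, $H$ is ample and $\ep(H)=1$. There is $0<\delta\ll1$ with
\[
K_XH^{n-1}\le\delta H^n\quad\text{and}\quad2\ch_2(\Omega^1_X)H^{n-2}\ge-\delta^2H^n .
\]
Let $J\to X$ be the bundle of $2$-jets of maps $(\C^n,0)\to X$. Its fibre is an affine space, of dimension $g$ say, with coordinates of weights $1$ and $2$. The invertible jets form a principal bundle $\cP\subset J$ under $G=U\rtimes\mathrm{GL}_n$, where $U$ is a vector group.

\subsection{Functions of small height}

In this subsection, on a complete intersection $Y\subset X$, degrees and $\ch_2$ are evaluated against powers of $H$ and divided by $H^{\dim Y}Y$.

By generic semipositivity, the slopes of $\Omega^1_X$ lie in $[0,\delta]$. So (B) gives $|K_X^2|+|\ch_2(\Omega^1_X)|\lesssim\delta^2$. Let $\cA_m$ be the bundle of polynomial functions of weight at most $m$ on the fibres of $J$. It is filtered by Schur powers of $\Omega^1_X$ of degree at most $m$. Hence
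\begin{equation}\label{eq-Am}
\text{the slopes of $\cA_m$ are }O(\delta m),\qquad|\ch_2(\cA_m)|\lesssim\delta^2m^2\rk\cA_m .
\end{equation}
Fix $N$ as in (D) for $\Omega^1_X$. Then \eqref{eq-Am} holds on every general complete intersection whose degrees are multiples of $N$. Indeed, a general complete intersection curve in it specializes to a union of general complete intersection curves of $|NH|$.

Say that a rational function on $J|_Y$ has \emph{type $(m,h)$} if it equals $a/b$ for maps $a,b\colon\cM\to\cA_m|_Y$, where $\cM$ is a line bundle of degree at least $-h$.

\begin{lem}\label{lem-ext}
Let $Y\subset Y'$ be general complete intersections as above, with $\dim Y\ge2$ and $Y\in|dH|_{Y'}|$. If $h\ge0$ and $d\ge C(h+\delta m)$, every function of type $(m,h)$ on $J|_Y$ extends to a function of type $(2m,d)$ on $J|_{Y'}$.
\end{lem}

\begin{proof}
Let $\varphi=a/b$. Put $\cV=\cA_{2m}^{\oplus2}|_{Y'}$, $r=\rk\cV$ and $\mu=h+\delta m$. Let $\mathcal{S}\subset\cV|_Y$ be the saturation of the image of $\cM\otimes\cA_m$ under $(a,b)$. It has rank $s\gtrsim r$ and slope $O(\mu)$. The kernel $\cV'$ of $\cV\to\cV|_Y/\mathcal{S}$ satisfies
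\[
\deg\cV'=-(r-s)d+O(r\mu),\qquad2\ch_2(\cV')=(r-s)d^2+O(r\mu d).
\]
Its slopes $\mu_i$ are at least $-d-O(\mu)$, and (B) gives
\[
\sum r_i(\mu_i+d/4)(\mu_i+d)\ge sd^2/4-O(r\mu d).
\]
If all $\mu_i\le-d/4$, the left-hand side is at most $O(r\mu d)$, which is impossible for large $C$. So the maximal destabilizing subsheaf $\cG\subset\cV'$ has slope greater than $-d/4$. In particular, it is not contained in $\cV(-Y)$.

Let $u,v\colon\cG\to\cA_{2m}$ be the two projections. We have $u=\varphi v$ along $Y$. So $u(x)v(y)-u(y)v(x)$ defines a map $\cG\otimes\cG\to\cA_{4m}(-Y)$, and this map vanishes by comparison of slopes. Hence $u/v$ is a well-defined rational function extending $\varphi$.

Write it in lowest terms over the function field of $Y'$. Its numerator and denominator span a saturated line subsheaf $\cM'\subset\cV$. By Gauss's lemma, $\cG$ embeds into $\cM'\otimes\cA_{2m}$. Therefore $\deg\cM'\ge-d/4-O(\delta m)\ge-d$.
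\end{proof}

\begin{prop}\label{prop-siegel}
There are functions $\varphi_1,\dots,\varphi_g$ of type $(Cm,C\delta m)$ on $J$ that define a generically finite map of degree $\gtrsim m^g$ on the general fibre.
\end{prop}

\begin{proof}
Put $k=C_1\delta m$ and $d_i=C_2^ik$, where $C_2$ is large and $C_1$ is much larger. Take general complete intersections $S=Y_0\subset\dots\subset Y_{n-2}=X$, with $Y_{i-1}$ of class $d_iH$ in $Y_i$.

Let $S_0$ be a general complete intersection surface of $|NH|$. Riemann--Roch, Serre duality, (D) and \eqref{eq-Am} give
\[
(\chi-h^2)\big(S_0,\cA_m(tH)\big)\ge\tfrac12\rk\cA_m\cdot(H^2S_0)\big(t_+^2-C\delta m(|t|+\delta m)\big).
\]
Specialize the equations of $S$ to powers of those of $S_0$, and filter the structure sheaf of the limit by monomials in the latter. Since $\chi$ is constant and $h^2$ is upper semicontinuous,
\begin{align*}
h^0\big(S,\cA_m(kH)\big)&\ge\sum_{0\le a_i<d_i/N}(\chi-h^2)\big(S_0,\cA_m((k-N|a|)H)\big)\\
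&\ge\rk\cA_m\cdot H^n\big(k^n/n!-C'\delta mk^{n-1}\big).
\end{align*}
Here $C'$ does not depend on $C_1$, so the result is $\gtrsim m^gk^nH^n$.

By (D), a subsheaf of $\cA_m(kH)|_S$ of rank $\rho$ has $\lesssim\rho k^nH^n$ sections. So the sections span a space of polynomials of dimension $\gtrsim m^g$ on the fibre over a general point of $S$. The convex hull of their leading exponents has volume $\gtrsim m^g$. Hence $g+1$ of these exponents span a simplex of volume $\gtrsim m^g$.

The ratios of the corresponding sections have type $(m,k)$. On the fibre they define a map whose degree is at least the index of the lattice spanned by the edges of the simplex, so it is $\gtrsim m^g$. Extend them to $X$ by Lemma~\ref{lem-ext}. The degree on the general fibre can only be larger.
\end{proof}

\subsection{A polarization of the frame bundle}

Fix a smooth projective $G\times G$-equivariant compactification $\overline G$ of $G$, with an effective ample divisor whose support is the boundary. Let $Y=\cP\times^G\overline G$, and let $\Xi$ be the induced relatively ample divisor. Put $q=1/\delta$.

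\begin{prop}\label{prop-frame}
After a $G$-equivariant modification of $Y$, there is a model $(Y,L,\gamma)$ of level $\delta$ with $\Xi\gamma\le\delta$ and $\ep(L)\ll q$. On the general fibre of $Y\to X$ we have $q\Xi\lesssim L\lesssim q\Xi$.
\end{prop}

\begin{proof}
Clear denominators in Proposition~\ref{prop-siegel}. We get a linear system in $|Cm\Xi+B|$, where $B$ is a divisor on $X$ with $BH^{n-1}\lesssim\delta mH^n$. Let $M$ be $q/m$ times its moving part. On the general fibre $M^g\gtrsim q^g$ and $M\lesssim q\Xi$, so $q\Xi\lesssim M$ there by (A). Put
\[
A=H+q\Xi+\tfrac qm(Cm\Xi+B).
\]
This divisor is big. The direct image of $kA$ on $X$ has rank $\lesssim(qk)^g$. It is filtered by twisted Schur powers of $\Omega^1_X$ with slopes $\lesssim k$. So $\vol(A)\lesssim q^gH^n$ by (D).

Let $d=\dim Y$. By Fujita approximation, the moving part $kL$ of $|kA|$ satisfies $L^d\ge\frac12\vol(A)$; it lives on an equivariant resolution. Using the positive intersection product \cite{BDPP, BFJ09}, put $\gamma=\langle A^{d-1}\rangle/\vol(A)$. Then $A\gamma=1$, and $\gamma$ has degree zero on exceptional divisors. So $L$, $H$, $M$ and $q\Xi$ have degree at most $1$. Every nef $M'$ over $Y$ has $M'L^{d-1}\le\vol(A)\,M'\gamma$, so (A) gives property (c). In particular $H\lesssim L$ and $M\lesssim L$, and the assertion on the fibres follows.

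The soldering forms and the vertical invariant forms give a nowhere vanishing volume form on $\cP$. Its orders along the boundary depend only on $n$, which gives (b). The divisor $K_Y+C\delta L$ is big on the general fibre, and $K_X$ is pseudo-effective. So Theorem~\ref{thm-wp} gives (a).

Finally, let $V\subset X$ be the Seshadri fibre of $H$ at scale $1$, of dimension $e>0$, and let $Y_V$ be its preimage. We have $L^{g+1}H^{n-1}\lesssim L^d\lesssim L^gH^n$. By (A) with $N=L^g$,
\[
\ep(L)^{g+e}\le L^{g+e}Y_V\lesssim L^gH^eY_V\lesssim q^g .\qedhere
\]
\end{proof}

\subsection{Vector fields with small poles}

\begin{defn}
Let $(Q,L,\gamma)$ be a model. Let $Q\to\overline Q$ be either the identity or a morphism with general fibre $\mathbb{P}^1$, and put $d=\dim\overline Q>0$. Let $v=1$ in the first case, and let $v$ be the $L$-degree of a fibre in the second. We say that $Q$ has \emph{size $R$ over $\overline Q$} if $L^{\dim Q}\lesssim vR^d$ and there is a nef divisor $\overline L\lesssim L$ on $\overline Q$ with $\ep(\overline L)\gtrsim R$.
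\end{defn}

\begin{lem}\label{lem-mult}
In this situation, a non-zero section of a line bundle $\cM$ on $Q$ has multiplicity $\lesssim R\deg\cM$ along a very general fibre. In particular, a rational function on $\overline Q$ whose polar divisor on $Q$ has degree $\ll1/R$ is constant.
\end{lem}

\begin{proof}
The moving part $M$ of $|\cM|$ satisfies $M\lesssim(\deg\cM)L$. If a member has multiplicity $t$ along a very general fibre, then
\[
t\,vR^{d-1}\lesssim M\,\overline L^{d-1}L^{\dim Q-d}\lesssim(\deg\cM)\,vR^d .\qedhere
\]
\end{proof}

\begin{prop}\label{prop-fields}
Let $(Q,L,\gamma)$ be a model of level $\lambda$ satisfying \eqref{eq-count}, of size $R$ over $\overline Q$. Suppose that $\Ga$ acts on $Q$, and that the general fibres of $Q\to\overline Q$ are closures of one-dimensional orbits. If $\lambda R\ll1$ and $\ep(L)\gg R$, then the tangent space at the generic point has a basis of $\Ga$-invariant rational vector fields whose polar divisors have degree $\ll1/R$.
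\end{prop}

\begin{proof}
Rescale so that $R=1$, and perturb $L$ to an ample class. Multiples of $L$ are $\Ga$-linearized. Put $V_k=H^0(Q,kL)$, and let $S_k\subset V_k\otimes V_k$ be the invariants of the diagonal action.

\step{Step 1: A polarization of the quotient of $Q\times Q$.}
Let $\partial$ generate the action and put $l=vk$, so that $\partial^{l+1}V_k=0$. For $s,s'\in V_k$, the section
\[
\sum_{i=0}^l(-1)^i\,\partial^is\otimes\partial^{l-i}s'
\]
lies in $S_k$. The space $V_k$ surjects onto the sections over a general fibre. So for general $y$ we can choose $s'$ with $\partial^is'(y)=0$ for $i<l$ and $\partial^ls'(y)\ne0$. Thus $S_k$ restricts onto $V_k$ on a general slice $Q\times\{y\}$.

For small $c$, the big divisor $k(L-c\overline L)$ has a non-zero invariant section, since $\Ga$ is unipotent. So $S_k$ contains the sections of $ck(\overline L_1+\overline L_2)$, up to a fixed factor. Here subscripts denote the two factors.

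Therefore, for large $k_0$, the moving part of $S_{k_0}$ defines a semi-ample divisor $k_0L_Z$ on a smooth equivariant model $Z$ of $(Q\times Q)/\Ga$. The divisor $L_Z$ restricts to $L$ on general slices, and $L_Z\gtrsim\overline L_1+\overline L_2$. In particular it is big, with $\ep(L_Z)\gtrsim1$. Let $Z\dashrightarrow B$ be its Seshadri fibration at scale $1$, with fibre $W$. We have $e+b=2d+1$.

\step{Step 2: We have $b\le d+1$.}
Choose $m$ with $1\ll m/k\le\min(\tau/8,1/\lambda)$. Let $\rho$ be the dimension of the space of $m$-jets of $S_k$ at a general point. By Proposition~\ref{prop-leaf}(3), $\rho\gtrsim k^em^b$. So it suffices to show that $\rho\lesssim k^dm^{d+1}$.

Filter $S_k$ by the order of vanishing along the diagonal of $Q\times Q$. The $i$-th graded piece consists of invariant sections of $S^i\Omega^1_Q\otimes\cO(2kL)$. Multiply them by $vk+1$ elements of $V_k$ with distinct orders of nilpotency under $\partial$. The products are independent. By \eqref{eq-count} and $L^{d+1}\lesssim v$, the piece has dimension $\lesssim(i+1)^dk^d$ for $i\lesssim m$. Hence, for a constant $C_1$, the sections vanishing to order $(C_1+1)m$ along the diagonal form a subspace of codimension $\rho_0\lesssim k^dm^{d+1}$.

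Suppose that $\rho\ge2\rho_0$. Then every wedge of the $m$-jets of $\rho$ elements of $S_k$ vanishes to order at least $\nu=C_1\rho m/2$ along the diagonal. Since $S_k$ is stable under $\Ga\times1$, it vanishes to the same order along all translates of the diagonal. Restrict a non-zero wedge to a very general slice $Q\times\{y\}$, and take its leading component for the filtration by order. We get a non-zero section of
\[
(\Omega^1_Q)^{\otimes i}\otimes\cO(\rho kL),\qquad i\le\rho m,
\]
vanishing to order $\nu$ along the fibre through $y$. Blow up this fibre, with exceptional divisor $E$. By (C) and \cite{BDPP}, the divisor
\[
\rho kL+i(K_Q+C\lambda L)-(\nu-id)E
\]
is pseudo-effective. Adding $L$ makes it big, so Lemma~\ref{lem-mult} gives $\nu\lesssim\rho m$, with a constant independent of $C_1$. This is absurd for large $C_1$. Hence $\rho<2\rho_0$.

\step{Step 3: The vector fields.}
A general slice maps generically finitely to $B$. Otherwise $W$ meets it in a subvariety $F$ of dimension $a>0$ through a very general point. Then
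\[
L^aF\lesssim L_Z^a\,\overline L_2^{e-a}\,W\lesssim1,
\]
contrary to $\ep(L)\gg1$. So $b=d+1$, and by symmetry the foliation $\cF$ of $Q\times Q\dashrightarrow B$ is generically complementary to both factors.

Regard $\gamma$ as a movable class on $Q\times Q$ carried by the slices $Q\times\{y\}$. Proposition~\ref{prop-leaf}(4) gives $\deg\cF\ge-o(1)$. On a general slice, the second projection $\cF\to\cO^{\oplus(d+1)}$ therefore degenerates along a divisor $P$ of degree $o(1)$. Its inverse, followed by the first projection, is a generic isomorphism $\cO^{\oplus(d+1)}\to T_Q(P)$. The resulting vector fields are invariant because $\cF$ is invariant under $\Ga\times1$.
\end{proof}

\subsection{From vector fields to abelian varieties}

\begin{prop}\label{prop-kummer}
Let $(Q,L,\gamma)$ be a model of level $\lambda$ and of size $R$ over $\overline Q$, with $\lambda R\ll1$. Let $\pi\colon Q\dashrightarrow V$ be a fibration that factors through $\overline Q$, with $V$ non-uniruled and of positive dimension. Let $\mathfrak{s}$ be a Lie algebra of rational vector fields that trivializes $T_Q$ in codimension one outside a reduced divisor $D$ of degree $\lesssim\lambda$. Assume that a subspace of $\mathfrak{s}$ spans the foliation of $\pi$. Then $V$ is fibred by Kummer varieties.
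\end{prop}

\begin{proof}
By flattening and resolution, choose $V$ smooth so that every prime divisor of $Q$ dominates $V$ or a divisor of $V$. Let $D_V$ be the sum of the prime divisors of $V$ that are not dominated, with ramification index one, by a prime divisor of $Q$ outside $D$. We may arrange that $D_V$ is snc.

\step{Step 1: $K_V+\frac12D_V$ is not big.}
Let $\cN$ be the conormal sheaf of $\pi$. Over a component $\{z=0\}$ of $D_V$, the form $dz/z^{1/2}$ has order $r/2-1$ along a divisor of ramification index $r$. Either $r\ge2$, or the divisor lies in $D$. So sections of $m(K_V+\frac12D_V)$ pull back to sections of $m(\det\cN+D)$, which has degree $\lesssim\lambda m$. By Lemma~\ref{lem-mult}, they have multiplicity $\ll m$ at a very general point. Hence $\vol(K_V+\frac12D_V)\ll1$, and this volume is zero by the uniform lower bound of \cite{HMX13}.

\step{Step 2: A local system of vector fields.}
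Let $Q^0$ be the open set on which $\mathfrak{s}$ trivializes $T_Q$ and $\pi$ is defined. By Lie's theorem, the germs of holomorphic vector fields commuting with $\mathfrak{s}$ form a local system on $Q^0$ that spans $T_Q$. They preserve the foliation of $\pi$. So they project to germs of vector fields on $V$ wherever $\pi$ is a submersion.

The space of projected germs is locally constant along a general fibre of $Q^0\to V$, hence constant. These spaces form a local system $\mathcal{K}$ of vector fields, spanning $T_V$, on a dense open subset of $V$. Over a general point of any prime divisor outside $D_V$ there is a point of $Q^0$ at which $\pi$ is a submersion. Therefore $\mathcal{K}$ extends, as a local system of holomorphic vector fields, to $V\setminus D_V$.

\step{Step 3: The abelian factor.}
By Theorem~\ref{thm-gmm} and Step 1, the Iitaka fibration of $K_V+\frac12D_V$ has general fibre $F$ of positive dimension. Resolve it and add the exceptional divisors to $D_V$. This does not change the log canonical ring, since the pair is canonical. By Theorem~\ref{thm-gmm} again, there is a birational contraction $F\dashrightarrow F'$ with $K_{F'}+\frac12D'\sim_\Q0$, where $D'$ is the image of $D_V|_F$. As $F$ is not uniruled, $D'=0$ and $F'$ has canonical singularities. So an open subset of $F'$, with complement of codimension at least two, embeds into $F\setminus D_V$.

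Suppose that $F'$ has augmented irregularity zero. By \cite[Theorem 1.14]{GKP16b} and \cite[Theorem I]{GGK19}, the local system $\mathcal{K}$ becomes trivial on a quasi-\'etale cover of $F'$. There $T_V|_F$ is generically generated by sections and has torsion determinant, so it is trivial. Its dual surjects onto $\Omega^1_F$. The cover thus has non-zero reflexive $1$-forms, a contradiction.

By \cite{GKP16c}, there is then a quasi-\'etale cover $A\times F''\to F'$, where $A$ is an abelian variety of positive dimension and $F''$ has augmented irregularity zero. The foliation by the copies of $A$ is compatible with further quasi-\'etale covers, so it descends to a canonical foliation on $F'$. Its leaves are Kummer varieties. They form a fibration of $F$, and hence of $V$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-flat}]
Take the model of Proposition~\ref{prop-frame} and put $R=\ep(L)\ll q$. Resolve the Seshadri fibration at scale $R$ equivariantly. Let $\cF$ be its foliation and $W$ its general fibre, of dimension $e$. Put $\lambda=\delta+1/\tau\ll1/R$. By Propositions~\ref{prop-leaf} and~\ref{prop-her}, $\deg\cF\ge-C\lambda$, and $W$ is a model of level $\lambda$ and of size $R$ over itself.

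The bundle $\cP$ carries the canonical $1$-form $\vartheta$ with values in $\C^n\oplus\mathfrak{gl}_n$; see \cite{Kob72}. Its kernel is tangent to the $U$-orbits, and the kernel of its $\C^n$-component is tangent to the fibres over $X$. Both $\vartheta$ and $d\vartheta$ have poles bounded by $C\Xi$.

\step{Case 1: $\vartheta$ is generically injective on $\cF$.}
Choose components $\vartheta_1,\dots,\vartheta_e$ that are independent on $\cF$. Their wedge is a section of $\det\cF^\vee(C\Xi)$, so the dual basis $\xi_1,\dots,\xi_e$ of $\cF$ has poles of degree $\lesssim\lambda$. The same holds for the functions $\vartheta(\xi_i)$ and $\vartheta_l([\xi_i,\xi_{i'}])=-d\vartheta_l(\xi_i,\xi_{i'})$. By Definition~\ref{def-model}(c), the pencils defined by these functions have moving part $\lesssim\lambda L$. So the functions are constant on $W$ by Lemma~\ref{lem-mult}.

Thus the $\xi_i|_W$ span a Lie algebra, and a subspace of it spans the foliation of $W\to X$. Take for $D$ the reduced divisor of poles of the $\xi_i$ and $\vartheta_i$, made snc, in Proposition~\ref{prop-her}. The map $W\to X$ is not constant, since $L^eW\lesssim R^e\ll q^e$. Its image passes through a very general point of $X$, so it is not uniruled. Hence Proposition~\ref{prop-kummer} applies to the Stein factorization of $Q=W\to X$.

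\step{Case 2: $\cF$ meets $\ker\vartheta$.}
By equivariance, the stabilizer of $W$ in $U$ is a non-zero subspace. Choose a line $\Ga$ in it, and resolve the rational quotient $W\to\overline W$ equivariantly. The general orbit closure has $L$-degree $v\asymp q$. In particular $e\ge2$.

The Jordan blocks of $\Ga$ on $H^0(W,kL)$ have size at most $vk+1$. So the invariants have dimension at least $h^0(W,kL)/(vk+1)$. By Fujita approximation for graded linear series \cite{KK12}, there is a nef divisor $\overline L\lesssim L$ on a model of $\overline W$ with
\[
v\,\overline L^{e-1}\asymp L^eW\lesssim R^e .
\]
Hence $\overline R=\ep(\overline L)\ll R$. Let $\overline Q$ be the Seshadri fibre of $\overline L$ at scale $\overline R$, of dimension $d>0$. Let $Q$ be its preimage in $W$, after an equivariant resolution. By Propositions~\ref{prop-leaf}(4) and~\ref{prop-her}, $Q$ is a model of level $\ll1/\overline R$ satisfying \eqref{eq-count}. Since $L^2\overline L^{e-2}W\lesssim L^eW\lesssim L\overline L^{e-1}W$, fact (A) with $N=L$ gives
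\[
L^{d+1}Q\lesssim L\overline L^dQ\lesssim v\overline R^d\ll q^{d+1}.
\]
So $Q$ has size $\overline R$ over $\overline Q$, and $Q\to X$ is not constant. Also $\ep(L|_Q)\ge R\gg\overline R$.

Proposition~\ref{prop-fields} now gives a basis of invariant vector fields with poles of degree $\ll1/\overline R$. Their wedge has zeros of such degree too, because $|\deg K_Q|\ll1/\overline R$. Their structure functions are invariant, so they are constant by Lemma~\ref{lem-mult}. For the same reason, any two such bases have the same span. We thus obtain a Lie algebra $\mathfrak{s}$ defined over the ground field.

Let $Q\to V\to X$ be the Stein factorization. As $V$ is not uniruled, the conormal sheaf of $Q\to V$ has non-negative degree. The ratios of its Pl\"ucker coordinates in our basis are therefore invariant functions with poles of degree $\ll1/\overline R$, hence constants. So a subspace of $\mathfrak{s}$ spans the foliation of $Q\to V$. After increasing the level, Proposition~\ref{prop-kummer} applies again.

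\step{Descent to $X$.}
In both cases $Q$ is the general fibre of a fibration of $\cP$. Composing, we obtain a fibration of $\cP$ whose general fibres map onto Kummer subvarieties of $X$. These subvarieties form an irreducible family $\mathcal{X}\to T$, with $T$ in the Chow variety. The map $\cP\to X$ factors through a dominant map $\cP\dashrightarrow\mathcal{X}$.

After a generically finite base change of $T$, the general member is the image of a generically finite morphism $\widetilde A\to X$, varying in a smooth family, where $\widetilde A$ is a modification of an abelian variety. Let $\mathcal{Q}$ be its normal sheaf modulo torsion. The tangent space of $T$ injects into $H^0(\mathcal{Q})$ and generates $\mathcal{Q}$ generically.

On the other hand, $K_{\widetilde A}-K_X-\det\mathcal{Q}$ is effective, and $K_X$ is pseudo-effective. So $\mathcal{Q}$ has degree at most zero on general complete intersection curves of the abelian variety. It is therefore trivial on these curves, and $h^0(\mathcal{Q})\le\rk\mathcal{Q}$. Hence $\mathcal{X}\to X$ is generically finite. It is birational because $\cP\to X$ has connected fibres. So $X$ is fibred by Kummer varieties, which is the required contradiction.
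\end{proof}

\end{document}
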